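\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\UW}{UW}

\begin{document}

\title[Weighted Jang Graphs and the Bottom Spectrum]
{Weighted Jang Graphs and Generalizations of Cheng's Bottom Spectrum Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Cheng's theorem bounds the bottom of the spectrum of a complete $n$-manifold by $(n-1)^2/4$, assuming that $\Ric\geq-(n-1)$. We show that on the universal cover of any closed aspherical manifold the scalar curvature bound $R\geq -n(n-1)$ is enough, and that equality occurs only for hyperbolic metrics. No spin structure or form of the Novikov conjecture is assumed. The inequality also holds on every complete manifold of infinite Urysohn $(n-2)$-width which is bi-Lipschitz to one with Ricci curvature bounded below. The main step is a passage from spectral to pointwise positivity. Namely, a manifold of bounded geometry on which $-\Delta+cR$ has positive bottom spectrum, for some $c\geq\frac{n-1}{4n}$, is bi-Lipschitz to a manifold of uniformly positive scalar curvature. This range of $c$ is optimal. The new metric is conformal to the graph of a solution to a weighted Jang equation, and the applications follow by combining the construction with the recent Urysohn width theorem of OpenAI.
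\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

In \cite{Cheng}, Cheng proved that if a complete noncompact Riemannian $n$-manifold satisfies $\Ric\geq-(n-1)$, then the bottom $\Lambda_0$ of the spectrum of its Laplacian is no larger than that of hyperbolic space:
\begin{equation}\label{cheng}
\Lambda_0\leq\frac{(n-1)^2}{4}.
\end{equation}
For universal covers of closed manifolds, X.~Wang \cite{XWang} showed that equality characterizes hyperbolic metrics. The scalar curvature bound $R\geq-n(n-1)$ cannot imply \eqref{cheng} by itself, since a metric with $R>0$ and $\Lambda_0>0$ may be scaled down at will. One expects, however, that it does so on manifolds which are too large to carry uniformly positive scalar curvature.

Estimates of this kind were obtained for covers of closed spin manifolds, under index theoretic assumptions, by Ono \cite{Ono} and Mathai \cite{Mathai}, and the sharp constant was found by Davaux \cite{Davaux}. Munteanu-Wang \cite{MW1,MW2} treated dimension 3. Wang-Zhu \cite{WZ} established \eqref{cheng}, together with a rigidity statement, for universal covers of closed aspherical manifolds whose fundamental group satisfies the strong Novikov conjecture. They also proved it for uniformly contractible manifolds of bounded geometry which satisfy the coarse Novikov conjecture. The \textit{generalized Cheng conjecture}, which arises from their work, asserts that such hypotheses of Novikov type are unnecessary. It contains the statement that closed aspherical manifolds admit no metric of positive scalar curvature, which was proved only recently by OpenAI \cite{OAI1,OAI4}. The spectral form \cite{OAI2,OAI3} of that work gives the weaker bound $\Lambda_0\leq n(n-1)/4$.

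In this paper we prove the conjecture for all closed aspherical manifolds, including the case of equality, and for all uniformly contractible manifolds under a local assumption much weaker than bounded geometry. Manifolds are taken to be smooth, connected, without boundary, and of dimension $n\geq2$. Following Hirsch-Kazaras-Khuri-Zhang \cite{HKKZ}, for $c\in\mathbb{R}$ the \textit{$c$-spectral constant} of $(M^n,g)$ is
\begin{equation}
\Lambda_c=\inf\left\{\int_{M^n}\left(|\nabla\phi|^2+cR\phi^2\right)dV\ \Big|\ \phi\in C_c^\infty(M^n),\ \int_{M^n}\phi^2dV=1\right\}.
\end{equation}
It was discovered in \cite[Theorem 1.2]{HKKZ}, by means of a Kato inequality for Callias operators, that band width estimates survive when a positive lower bound for $R$ is replaced by $\Lambda_c>0$ with $c>\frac{n-1}{4n}$. This is exactly the threshold relevant to \eqref{cheng}, because $R\geq-n(n-1)$ implies
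\begin{equation}\label{link}
\Lambda_{c_*}\geq\Lambda_0-\frac{(n-1)^2}{4},\qquad\text{where }c_*=\frac{n-1}{4n}.
\end{equation}
In the same paper Jang's equation is used to produce metrics with a positive spectral constant. We combine these two ideas, by proving a Kato-type inequality on a Jang graph which reaches the threshold $c_*$.

Our first result shows that throughout this range, spectral positivity can be traded for pointwise positivity. A complete manifold has \textit{bounded geometry} if its injectivity radius is positive and each covariant derivative of its curvature tensor, of order zero or higher, is bounded. Two metrics are \textit{bi-Lipschitz} if $K^{-1}g\leq g'\leq Kg$ for a constant $K$.

\begin{theorem}\label{T:pointwise}
Let $(M^n,g)$ be a complete Riemannian manifold of bounded geometry. If $\Lambda_c>0$ for some $c\geq\frac{n-1}{4n}$, then $M^n$ admits a metric $g'$ of bounded geometry which is bi-Lipschitz to $g$ and satisfies $\inf R_{g'}>0$.
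\end{theorem}

Hyperbolic space shows that this fails for every $c<\frac{n-1}{4n}$. On a closed manifold the theorem is a consequence of a conformal change by a power of the principal eigenfunction. On a noncompact manifold the corresponding function may grow or decay exponentially, so that such a change destroys completeness or uniform positivity. We stretch the metric along a Jang graph, in such a way that the logarithm of the eigenfunction differs by a bounded amount from a function with very small gradient. Only the bounded difference is then used as a conformal exponent.

If one asks only for a spectral conclusion, with $c=\frac14$, then bounded geometry may be replaced by a Harnack inequality for a single function.

\begin{theorem}\label{T:spectral}
Let $(M^n,g)$ be a complete Riemannian manifold, and let $c>\frac{n-1}{4n}$, $\Lambda>0$, and $K>1$. Suppose that a smooth function $\psi>0$ satisfies
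\begin{equation}\label{hyp}
-\Delta\psi+cR\psi\geq\Lambda\psi,\qquad\quad \psi(x)\leq K\psi(y)\quad\text{whenever }d(x,y)\leq1.
\end{equation}
Then there is a metric $\bar g\geq g$ with $\Lambda_{\frac14}(\bar g)\geq\bar\Lambda$, where $\bar\Lambda>0$ depends only on $n$, $c$, $\Lambda$, and $K$.
\end{theorem}

We now turn to the bottom spectrum. The \textit{Urysohn $k$-width} $\UW_k(M^n,g)$ is the infimum of the numbers $D$ for which there is a continuous map from $M^n$ to a simplicial complex of dimension at most $k$, all of whose fibers have diameter at most $D$. A manifold is \textit{uniformly contractible} if for each $r$ there is a $\rho(r)$ such that every ball of radius $r$ is null-homotopic in the concentric ball of radius $\rho(r)$.

\begin{theorem}\label{T:cheng}
Let $(M^n,g)$, $n\geq3$, be a complete Riemannian manifold with $R\geq-n(n-1)$. Assume that $g$ is bi-Lipschitz to a metric $g_0$ whose Ricci curvature is bounded below. If $\Lambda_0\geq\frac{(n-1)^2}{4}+\varepsilon$ for some $\varepsilon\in(0,1]$, then
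\begin{equation}\label{widthbound}
\UW_{n-2}(M^n,g)\leq e^{C/\varepsilon},
\end{equation}
where $C$ depends only on $n$, the bi-Lipschitz constant, and the lower bound for $\Ric_{g_0}$. In particular, \eqref{cheng} holds if $\UW_{n-2}(M^n,g)=\infty$, and hence if $(M^n,g)$ is uniformly contractible.
\end{theorem}

The metric $g_0$ serves only to provide a Harnack inequality on unit balls, and does not affect the constant in \eqref{cheng}. We have not been able to dispense with this local assumption altogether. It holds automatically for covers of closed manifolds, where we also obtain rigidity.

\begin{theorem}\label{T:rigidity}
Let $(M^n,g)$ be a regular Riemannian cover of a closed manifold with $R\geq-n(n-1)$. Assume that no metric bi-Lipschitz to $g$ has uniformly positive scalar curvature. Then \eqref{cheng} holds, and equality implies that $g$ has constant sectional curvature $-1$.
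\end{theorem}

Thus each obstruction to uniformly positive scalar curvature in a bi-Lipschitz class yields the sharp spectral estimate, whatever the method behind it. The proofs of Theorems \ref{T:pointwise}, \ref{T:spectral}, and \ref{T:rigidity} use only standard elliptic theory. Theorem \ref{T:cheng} and the following corollary rely in addition on the width theorem of \cite{OAI2,OAI3}, which is stated below as Theorem \ref{T:OAI}.

\begin{corollary}\label{C:aspherical}
Let $N^n$, $n\geq3$, be a closed aspherical Riemannian manifold with $R\geq-n(n-1)$. Then its universal cover satisfies $\Lambda_0\leq\frac{(n-1)^2}{4}$, with equality if and only if $N^n$ has constant sectional curvature $-1$. In particular, the Cheeger constant of the universal cover is at most $n-1$.
\end{corollary}

The paper is arranged in the following way. Section \ref{sec2} contains the Jang graph construction and the proofs of Theorems \ref{T:pointwise} and \ref{T:spectral}. The remaining results are proved in Section \ref{sec3}, which ends with a comparison to earlier work and some examples. The weighted Jang equation is solved in Appendix \ref{appA}.

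\section{The Jang Graph Approach}\label{sec2}

In this section we establish Theorems \ref{T:pointwise} and \ref{T:spectral}. Both follow from one graph and one inequality, with two different choices of conformal factor.

\subsection{Background}
For a smooth function $\varphi$, Perelman's weighted scalar curvature \cite{Perelman} is
\begin{equation}
R_\varphi=R+2\Delta\varphi-|\nabla\varphi|^2.
\end{equation}
An integration by parts gives, for $\phi\in C_c^\infty(M^n)$,
\begin{equation}\label{form}
\int_{M^n}\left(4|\nabla\phi|^2+R\phi^2\right)dV=\int_{M^n}\left(|2\nabla\phi+\phi\nabla\varphi|^2+R_\varphi\phi^2\right)dV,
\end{equation}
and so $4\Lambda_{\frac14}\geq\inf R_\varphi$. Under a conformal change $\bar g=e^{2f}g$ we have
\begin{equation}\label{conf0}
e^{2f}\bar R=R-2(n-1)\Delta f-(n-1)(n-2)|\nabla f|^2,\qquad e^{2f}\bar\Delta=\Delta+(n-2)\langle\nabla f,\nabla\,\cdot\,\rangle.
\end{equation}
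If the weight is changed to $\bar\varphi=\varphi+(n-1)f$, then the terms $\Delta f$ cancel and
\begin{equation}\label{conf1}
e^{2f}\bar R_{\bar\varphi}=R_\varphi-2\langle\nabla f,\nabla\varphi\rangle-(n-1)|\nabla f|^2.
\end{equation}

Next let $u$ be a smooth function and $T>0$ a constant. The graph $\{t=Tu(x)\}$ in $(M^n\times\mathbb{R},g+dt^2)$ will be identified with $M^n$, and quantities formed with its induced metric will carry a hat. Set
\begin{equation}
\hat g=g+T^2du^2,\qquad W=\sqrt{1+T^2|\nabla u|^2},\qquad J=\frac{T\nabla u}{W},\qquad\hat\varphi=\varphi+\log W.
\end{equation}
The downward unit normal is $\nu=J-W^{-1}\partial_t$. Let $A=\nabla\nu$ be the second fundamental form, and denote the normal derivative of the weight and the weighted mean curvature by
\begin{equation}
q=\langle\nabla\varphi,J\rangle,\qquad\quad H=\Tr A-q=\Div J-\langle\nabla\varphi,J\rangle.
\end{equation}
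The tangential part of $\partial_t$ is $e=T\hat\nabla u=\partial_t+W^{-1}\nu$. Differentiating $W^{-1}=-\langle\nu,\partial_t\rangle$, and using that $\varphi$ does not depend on $t$, we find
\begin{equation}\label{basic}
\hat\nabla\log W=WA(e),\qquad\langle\hat\nabla\varphi,e\rangle=\frac qW,\qquad|\nabla\varphi|^2=|\hat\nabla\varphi|^2+q^2.
\end{equation}
Furthermore $|e|\leq1$, and the divergence of $e$ along the graph is $W^{-1}\Tr A$. Therefore
\begin{equation}\label{ubounds}
|\hat\nabla u|\leq\frac1T,\qquad\quad|\hat\Delta u|\leq\frac{\sqrt n\,|A|}{T}.
\end{equation}

The next lemma is a weighted form of the Schoen-Yau identity for Jang graphs \cite{SY}, see also \cite[Section 6]{HKKZ} and \cite{OAI2}. We write $\mathcal{L}=\hat\Delta-\langle\hat\nabla\varphi,\hat\nabla\,\cdot\,\rangle$.

\begin{lemma}\label{L:identity}
For all smooth functions $u$ and $\varphi$,
\begin{equation}\label{jacobi}
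\mathcal{L}W^{-1}=-\left(|A|^2+\Ric(J,J)+\nabla^2\varphi(J,J)+J(H)\right)W^{-1},
\end{equation}
and
\begin{equation}\label{identity}
\hat R_{\hat\varphi}=R_\varphi+|A|^2+H^2+|\hat\nabla\log W|^2+2J(H).
\end{equation}
\end{lemma}

\begin{proof}
A normal variation of speed $\omega$ changes the weighted mean curvature at the rate
\begin{equation}
-\mathcal{L}\omega-\left(|A|^2+\Ric(J,J)+\nabla^2\varphi(J,J)\right)\omega.
\end{equation}
Translation by $-\partial_t=W^{-1}\nu-e$ leaves $H$ unchanged. Hence for $\omega=W^{-1}$ this rate equals $e(H)=W^{-1}J(H)$, which is \eqref{jacobi}. Equivalently,
\begin{equation}
\hat\Delta\log W=|\hat\nabla\log W|^2+\langle\hat\nabla\varphi,\hat\nabla\log W\rangle+|A|^2+\Ric(J,J)+\nabla^2\varphi(J,J)+J(H).
\end{equation}
The Gauss equation and the formula for the Laplacian on a hypersurface give
\begin{equation}
\hat R=R-2\Ric(J,J)+(\Tr A)^2-|A|^2,\qquad\hat\Delta\varphi=\Delta\varphi-\nabla^2\varphi(J,J)-q\Tr A.
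\end{equation}
Insert these three formulas into $\hat R+2\hat\Delta\hat\varphi-|\hat\nabla\hat\varphi|^2$. The Ricci and Hessian terms cancel, and \eqref{identity} follows from \eqref{basic} and $(\Tr A)^2-2q\Tr A+q^2=H^2$.
\end{proof}

Since the graph has dimension $n$, the Cauchy-Schwarz inequality gives $|A|^2+H^2\geq\frac{q^2}{n+1}$. This would lead only to the range $c>\frac{n}{4(n+1)}$. To reach $c_*$ we use the vector field
\begin{equation}
Z=\hat\nabla\log W+\frac1n\hat\nabla\varphi,
\end{equation}
and the following improvement, which plays the role of the Kato inequality in \cite[Section 3]{HKKZ}.

\begin{lemma}\label{L:kato}
At every point, $|A|^2+H^2+|Z|^2\geq\frac1nq^2$.
\end{lemma}

\begin{proof}
Where $e=0$ we have $q=0$, and there is nothing to prove. Elsewhere let $e_1=e/|e|$ and $a=A(e_1,e_1)$. The remaining $n-1$ diagonal entries of $A$, together with $-H$, are $n$ numbers whose sum is $q-a$. Thus
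\begin{equation}
|A|^2+H^2\geq\frac{(q-a)^2}{n}\geq\frac{q^2}{n}-\frac2naq.
\end{equation}
On the other hand, \eqref{basic} and the inequality $(x+y)^2\geq2xy$ produce
\begin{equation}
|Z|^2\geq\langle Z,e_1\rangle^2=\left(W|e|a+\frac{q}{nW|e|}\right)^2\geq\frac2naq.
\end{equation}
The lemma follows by adding the two estimates.
\end{proof}

\subsection{The main inequality}
Suppose that $c>c_*$ and that $\psi>0$ satisfies the differential inequality in \eqref{hyp}. Define
\begin{equation}\label{constants}
\varphi=-\frac{1}{2c}\log\psi,\qquad\lambda=\frac\Lambda c,\qquad\delta=\min\left\{4c-\frac{n-1}{n},\,1\right\}>0.
\end{equation}
Then $R+2\Delta\varphi-4c|\nabla\varphi|^2=R-c^{-1}\psi^{-1}\Delta\psi\geq\lambda$, and consequently
\begin{equation}\label{start}
R_\varphi\geq\lambda+\left(\delta-\frac1n\right)|\nabla\varphi|^2.
\end{equation}
Assume further that there are a smooth function $\varphi_0$ and a constant $L>0$ with
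\begin{equation}\label{coarse}
|\nabla\varphi_0|\leq L,\qquad\quad|\varphi-\varphi_0|\leq L.
\end{equation}
Choose
\begin{equation}
\mu=\frac12\sqrt{\frac\lambda\delta},\qquad\beta=\frac{\sqrt{\delta\lambda}}{4L},\qquad T^2=\frac{4(n+4)}{\delta\lambda},
\end{equation}
and let $\Phi(s)=\mu\tan(\beta s)$ for $|s|<\frac{\pi}{2\beta}$. As with the potentials used in band width estimates, this function solves a Riccati equation, namely
\begin{equation}\label{riccati}
2L\Phi'=\frac\lambda4+\delta\Phi^2.
\end{equation}
By Proposition \ref{P:existence} there is a smooth function $u$ with $|u-\varphi_0|<\frac{\pi}{2\beta}$ which solves the weighted Jang equation
\begin{equation}\label{jang}
H=\Phi(u-\varphi_0).
\end{equation}
In particular
\begin{equation}\label{Fbound}
\frac{|u-\varphi|}{n}\leq F:=\frac Ln\left(1+\frac{2\pi}{\sqrt{\delta\lambda}}\right).
\end{equation}

Both proofs will make use of the quantity
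\begin{equation}
\mathcal{Q}=R_\varphi+\frac1n|\hat\nabla\varphi|^2+|A|^2+H^2+|Z|^2+2J(H).
\end{equation}

\begin{proposition}\label{P:main}
With these choices,
\begin{equation}\label{main}
\mathcal{Q}\geq\frac\lambda2+\frac2T\left(|Z|+|\nabla\varphi|+\sqrt n\,|A|\right)+\frac{1}{T^2}.
\end{equation}
\end{proposition}

\begin{proof}
From \eqref{start} and \eqref{basic} we have
\begin{equation}
R_\varphi+\frac1n|\hat\nabla\varphi|^2\geq\lambda+\delta|\nabla\varphi|^2-\frac{q^2}{n}.
\end{equation}
Apply Lemma \ref{L:kato} to the fraction $1-\delta$ of $|A|^2+H^2+|Z|^2$. Since $\frac1nq^2\leq\frac12|\nabla\varphi|^2$, it follows that
\begin{equation}
\mathcal{Q}\geq\lambda+\frac\delta2|\nabla\varphi|^2+\delta\left(|A|^2+H^2+|Z|^2\right)+2J(H).
\end{equation}
Now $J(u)\geq0$ and $|J|\leq1$, so that \eqref{coarse}, \eqref{riccati}, and \eqref{jang} imply
\begin{equation}
2J(H)=2\Phi'\cdot\left(J(u)-J(\varphi_0)\right)\geq-2L\Phi'=-\frac\lambda4-\delta H^2.
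\end{equation}
Therefore $\mathcal{Q}\geq\frac{3\lambda}{4}+\frac\delta2|\nabla\varphi|^2+\delta|A|^2+\delta|Z|^2$. Finally, by Young's inequality and $\delta\leq1$,
\begin{equation}
\frac2T\left(|Z|+|\nabla\varphi|+\sqrt n\,|A|\right)+\frac1{T^2}\leq\delta|Z|^2+\frac\delta2|\nabla\varphi|^2+\delta|A|^2+\frac{n+4}{\delta T^2},
\end{equation}
and the last term equals $\lambda/4$.
\end{proof}

In the next two subsections we abbreviate $X=\hat\nabla\varphi$, $Y=\hat\nabla\log W$, and $U=\hat\nabla u$, and inner products are taken with respect to $\hat g$. Thus $Z=Y+\frac1nX$, and \eqref{identity} becomes
\begin{equation}\label{identity2}
\hat R_{\hat\varphi}=\mathcal{Q}+|Y|^2-|Z|^2-\frac1n|X|^2.
\end{equation}

\subsection{Proof of Theorem \ref{T:spectral}}
Let $L_0=\frac{1}{2c}\log K$. Applying the Harnack inequality \eqref{hyp} along a minimizing geodesic gives $|\varphi(x)-\varphi(y)|\leq L_0(1+d(x,y))$. Hence the function
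\begin{equation}
\varphi_1(x)=\inf_{y\in M^n}\left(\varphi(y)+L_0\,d(x,y)\right)
\end{equation}
is $L_0$-Lipschitz and satisfies $\varphi-L_0\leq\varphi_1\leq\varphi$. A smooth approximation \cite{GW} of $\varphi_1$ then yields a function $\varphi_0$ for which \eqref{coarse} holds with $L=2L_0$.

Let $u$ be as above, and set
\begin{equation}
f=\frac{u-\varphi}{n},\qquad\check g=e^{2f}\hat g,\qquad\check\varphi=\hat\varphi+(n-1)f.
\end{equation}
Using \eqref{conf1} and \eqref{identity2} we obtain
\begin{equation}
\begin{split}
e^{2f}\check R_{\check\varphi}&=\hat R_{\hat\varphi}-\frac2n\langle U-X,X+Y\rangle-\frac{n-1}{n^2}|U-X|^2\\
&=\hat R_{\hat\varphi}+\frac2n\langle X,Y\rangle+\frac{n+1}{n^2}|X|^2-\frac2n\langle U,Z\rangle-\frac{n-1}{n^2}|U|^2\\
&=\mathcal{Q}-\frac2n\langle U,Z\rangle-\frac{n-1}{n^2}|U|^2.
\end{split}
\end{equation}
By \eqref{ubounds} and Proposition \ref{P:main}, the right-hand side is at least $\lambda/2$. Since $|f|\leq F$, the rescaled metric $\bar g=e^{2F}\check g$ satisfies $\bar g\geq\hat g\geq g$ and $\bar R_{\check\varphi}\geq\frac\lambda2e^{-4F}$. It now follows from \eqref{form} that
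\begin{equation}\label{Lambdabar}
\Lambda_{\frac14}(\bar g)\geq\bar\Lambda:=\frac\lambda8e^{-4F}.
\end{equation}
This completes the proof.

\subsection{Proof of Theorem \ref{T:pointwise}}
As $R$ is bounded, $\Lambda_c$ depends continuously on $c$, and we may assume that $c>c_*$. There is a positive solution of $-\Delta\psi+cR\psi=\Lambda_c\psi$. It is the principal eigenfunction if $M^n$ is closed, and otherwise is given by \cite[Theorem 1]{FCS}. Because the geometry is bounded, the Harnack inequality and Schauder estimates in normal coordinates show that $\nabla\varphi$ and each of its covariant derivatives are bounded. We may therefore take $\varphi_0=\varphi$ and $\Lambda=\Lambda_c$. By the second part of Proposition \ref{P:existence}, the function $u-\varphi$ and each of its covariant derivatives are bounded as well. The same is then true of $\hat g$ and of
\begin{equation}
f'=\frac{u-\hat\varphi}{n-1}=\frac{u-\varphi-\log W}{n-1}.
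\end{equation}
Consequently $g'=e^{2f'}\hat g$ is bi-Lipschitz to $g$ and has bounded geometry.

According to \eqref{conf0},
\begin{equation}
\begin{split}
e^{2f'}R_{g'}&=\hat R_{\hat\varphi}+|X+Y|^2-\frac{n-2}{n-1}|X+Y-U|^2-2\hat\Delta u\\
&\geq\hat R_{\hat\varphi}+\frac{1}{n-1}|X+Y|^2-2|X+Y||U|-|U|^2-2\hat\Delta u.
\end{split}
\end{equation}
Observe that
\begin{equation}
|Y|^2+\frac1{n-1}|X+Y|^2=\frac{n}{n-1}|Z|^2+\frac1n|X|^2,\qquad\quad|X+Y|\leq|Z|+|\nabla\varphi|.
\end{equation}
Together with \eqref{identity2}, \eqref{ubounds}, and Proposition \ref{P:main}, this produces
\begin{equation}
e^{2f'}R_{g'}\geq\mathcal{Q}-\frac2T\left(|Z|+|\nabla\varphi|+\sqrt n\,|A|\right)-\frac1{T^2}\geq\frac\lambda2.
\end{equation}
Since $f'$ is bounded, we conclude that $\inf R_{g'}>0$.

\section{The Bottom Spectrum Inequality}\label{sec3}

In this section we prove Theorems \ref{T:cheng} and \ref{T:rigidity}, as well as Corollary \ref{C:aspherical}.

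\subsection{Background}
The following theorem is taken from the preprints \cite{OAI2}, for $n\geq4$, and \cite{OAI3}, for $n=3$.

\begin{theorem}[OpenAI]\label{T:OAI}
For each $n\geq3$ there is a constant $C_n$ with the following property. If a complete connected Riemannian $n$-manifold without boundary satisfies $-4\Delta+R\geq\sigma>0$ in the sense of quadratic forms, then its Urysohn $(n-2)$-width is at most $C_n/\sqrt\sigma$.
\end{theorem}

We also need a well known observation, going back to Gromov \cite{Gromov}.

\begin{lemma}\label{L:contractible}
A complete uniformly contractible manifold $(M^n,g)$ has $\UW_{n-2}=\infty$.
\end{lemma}

\begin{proof}
Suppose that $M^n$ maps to a complex of dimension at most $n-2$, with fibers of diameter at most $D$. Fix $x_0\in M^n$ and a compact smooth domain $\Omega$ containing $B_r(x_0)$. By compactness, $\Omega$ has a finite open cover by sets of diameter at most $D+1$, with each point lying in at most $n-1$ of them. Let $p:\Omega\to P$ be the map to the nerve given by a partition of unity, so that $\dim P\leq n-2$. Send each vertex of $P$ to a point of the corresponding set, and use uniform contractibility to extend this, one skeleton at a time, to a map $s:P\to M^n$. By general position we may assume that $s$ misses $x_0$.

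The distance between $s\circ p$ and the inclusion is bounded independently of $r$. A second induction over skeleta, applied to a fine triangulation of $\Omega$, gives a homotopy between these two maps whose tracks have diameter bounded independently of $r$. For large $r$ this homotopy keeps $\partial\Omega$ away from $x_0$. Hence $s\circ p$ has degree one modulo 2 at $x_0$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T:cheng}}
Let $\kappa=\frac{(n-1)^2}{4}+\varepsilon$. Since $\Lambda_0\geq\kappa>0$, the manifold is noncompact and there is a positive solution of $-\Delta\psi=\kappa\psi$, see \cite[Theorem 1]{FCS}. The Laplacian of $g$ is uniformly elliptic with respect to $g_0$. By Saloff-Coste \cite{SC}, positive solutions of its heat equation therefore satisfy the parabolic Harnack inequality on balls of any fixed radius, with a constant depending only on that radius and on the data named in the theorem. Applying this to $e^{-\kappa t}\psi$, we find that $\psi(x)\leq K\psi(y)$ whenever $d(x,y)\leq1$, where $K$ depends only on the same data.

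Define $c>c_*$ by $c\,n(n-1)=\frac{(n-1)^2}{4}+\frac\varepsilon2$. Then
\begin{equation}
-\Delta\psi+cR\psi\geq\left(\kappa-c\,n(n-1)\right)\psi=\frac\varepsilon2\psi,
\end{equation}
and Theorem \ref{T:spectral} provides a metric $\bar g\geq g$, necessarily complete, with $\Lambda_{\frac14}(\bar g)\geq\bar\Lambda$. Here $\delta$ and $\lambda$ in \eqref{constants} are comparable to $\varepsilon$. Thus \eqref{Fbound} and \eqref{Lambdabar} give $\bar\Lambda\geq e^{-C'/\varepsilon}$, with $C'$ depending only on $n$ and $K$. By Theorem \ref{T:OAI},
\begin{equation}
\UW_{n-2}(M^n,g)\leq\UW_{n-2}(M^n,\bar g)\leq\frac{C_n}{2\sqrt{\bar\Lambda}}\leq e^{C/\varepsilon}.
\end{equation}
The final assertion follows from Lemma \ref{L:contractible}.

\subsection{Proof of Theorem \ref{T:rigidity}}
By Theorem \ref{T:pointwise} and the hypothesis,
\begin{equation}\label{nonpositive}
\Lambda_{c_*}(g')\leq0\quad\text{for every metric $g'$ of bounded geometry bi-Lipschitz to $g$.}
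\end{equation}
Taking $g'=g$ and using \eqref{link} gives \eqref{cheng}.

Assume now that equality holds, and write $\gamma=c_*^{-1}=\frac{4n}{n-1}$. Choose $\psi>0$ with $-\Delta\psi=\frac{(n-1)^2}{4}\psi$, and define $b$ by $\psi^2=e^{-(n-1)b}$. Then
\begin{equation}\label{beq}
2\Delta b=(n-1)\left(1+|\nabla b|^2\right),
\end{equation}
and as before $\nabla b$ and each of its covariant derivatives are bounded. Consider the symmetric 2-tensor
\begin{equation}\label{Edef}
\begin{split}
\mathcal{E}&=\Ric+\psi^{-2}\left(\gamma\,d\psi\otimes d\psi-\nabla^2\psi^2+\left(1-\frac\gamma4\right)(\Delta\psi^2)\,g\right)\\
&=\Ric+(n-1)\left(\nabla^2b+db\otimes db\right)+\left(\Delta b-(n-1)|\nabla b|^2\right)g,
\end{split}
\end{equation}
and the nonnegative function
\begin{equation}
G[b]=R+n(n-1)+|\mathcal{E}|^2.
\end{equation}
We will find a solution of \eqref{beq} for which $G[b]$ vanishes identically.

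Let $h=-\mathcal{E}$ and $g_t=g+th$. For small $t>0$ this metric has bounded geometry and is bi-Lipschitz to $g$. Write $dV_t=e^{2j_t}dV$ and $dm=\psi^2dV$. Given $\zeta\in C_c^\infty(M^n)$, the function $\phi=\zeta\psi e^{-j_t}$ satisfies $\int\phi^2dV_t=\int\zeta^2dm$, and
\begin{equation}
I_t(\zeta):=\int\left(\gamma|d\phi|_{g_t}^2+R_{g_t}\phi^2\right)dV_t=\int\left(\gamma\left|d\zeta+\zeta\,d\log\psi-\zeta\,dj_t\right|^2_{g_t}+R_{g_t}\zeta^2\right)dm.
\end{equation}
The equation for $\psi$ implies that
\begin{equation}
I_0(\zeta)=\int\left(\gamma|\nabla\zeta|^2+\left(R+n(n-1)\right)\zeta^2\right)dm.
\end{equation}
Since $j_t=\frac t4\Tr h+O(t^2)$ in $C^1$, expanding in $t$ yields
\begin{equation}\label{expand}
I_t(\zeta)=I_0(\zeta)+t\int\mathcal{D}\,\zeta^2dm+O\left(\int\left(t|\nabla\zeta|^2+t|\zeta||\nabla\zeta|+t^2\zeta^2\right)dm\right),
\end{equation}
where the implied constant is independent of $\zeta$ and $t$, and
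\begin{equation}
\mathcal{D}=\Div\Div h-\Delta\Tr h-\langle\Ric,h\rangle-\gamma h(\nabla\log\psi,\nabla\log\psi)-\frac\gamma2\langle\nabla\log\psi,\nabla\Tr h\rangle.
\end{equation}
Moving the derivatives from $h$ to $\psi^2$ and comparing with the first line of \eqref{Edef}, we see that
\begin{equation}
\psi^2\mathcal{D}=-\psi^2\langle\mathcal{E},h\rangle+\Div(\psi^2V)=\psi^2|\mathcal{E}|^2+\Div(\psi^2V)
\end{equation}
for a bounded vector field $V$. After an integration by parts, the divergence may be absorbed into the error term of \eqref{expand}. Young's inequality then gives, for all small $t$,
\begin{equation}
I_t(\zeta)\geq\int\left(|\nabla\zeta|^2+tG[b]\zeta^2-Ct^2\zeta^2\right)dm.
\end{equation}
On the other hand, by \eqref{nonpositive} there is a nonzero $\zeta_t$ with $I_t(\zeta_t)\leq t^2\int\zeta_t^2dm$. It follows that
\begin{equation}\label{almost}
\int\left(|\nabla\zeta_t|^2+tG[b]\zeta_t^2\right)dm\leq(C+1)t^2\int\zeta_t^2dm.
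\end{equation}

Let $\Omega\subset M^n$ be a connected precompact smooth domain whose translates under the deck group cover $M^n$. This cover has finite multiplicity $k$. Hence on at least one translate $\sigma_t(\Omega)$ the function $\zeta_t$ is nonzero and \eqref{almost} holds, with integrals over $\sigma_t(\Omega)$ and the constant $k(C+1)$. Pull back by $\sigma_t$, add a constant to $b\circ\sigma_t$ so that it vanishes at a fixed point of $\Omega$, and normalize $\zeta_t\circ\sigma_t$ in $L^2(\Omega)$. Along a sequence $t\to0$, the translates of $b$ converge locally smoothly to a solution $b_\Omega$ of \eqref{beq} which obeys the same derivative bounds. By the Poincar\'e inequality, the translates of $\zeta_t$ subconverge in $L^2(\Omega)$ to a nonzero constant. Dividing the localized inequality by $t$, we conclude that $G[b_\Omega]=0$ on $\Omega$. Now let $\Omega$ exhaust $M^n$ and pass to a further limit. The result is a solution of \eqref{beq}, still denoted by $b$, for which
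\begin{equation}
R=-n(n-1),\qquad\quad\mathcal{E}=0\qquad\quad\text{on }M^n.
\end{equation}

Taking the trace of \eqref{Edef} and using \eqref{beq} gives
\begin{equation}
0=R+(2n-1)\Delta b-(n-1)^2|\nabla b|^2=\frac{n-1}{2}\left(|\nabla b|^2-1\right).
\end{equation}
Thus $|\nabla b|=1$ and $\Delta b=n-1$. The equation $\mathcal{E}(\nabla b,\nabla b)=0$ now reads $\Ric(\nabla b,\nabla b)=-(n-1)$, and Bochner's formula shows that $|\nabla^2b|^2=n-1$. Therefore
\begin{equation}
\left|\nabla^2b-(g-db\otimes db)\right|^2=(n-1)-2(n-1)+(n-1)=0.
\end{equation}
Following the gradient flow of $b$, we find that $(M^n,g)$ is a warped product $(\mathbb{R}\times\Sigma,\,db^2+e^{2b}g_\Sigma)$. Planes tangent to the level sets have sectional curvature $e^{-2b}K_\Sigma-1$, which must remain bounded as $b\to-\infty$. Hence $g_\Sigma$ is flat, and $g$ has constant sectional curvature $-1$.

\subsection{Proof of Corollary \ref{C:aspherical}}
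The universal cover of $N^n$ is uniformly contractible, and so is each metric bi-Lipschitz to it. By Theorem \ref{T:OAI} and Lemma \ref{L:contractible}, none of these metrics has uniformly positive scalar curvature. Theorem \ref{T:rigidity} then gives the inequality, and shows that equality forces $N^n$ to be hyperbolic. Conversely, equality holds for hyperbolic space. The last statement is a consequence of Cheeger's inequality, which bounds the Cheeger constant by $2\sqrt{\Lambda_0}$.

\subsection{Comparison to earlier results}
Besides \cite{WZ}, the strongest previous results known to us are the following two. Theorem \ref{T:OAI} concerns the value $c=\frac14$, and applied directly it gives $\Lambda_0\leq\frac{n(n-1)}{4}$ on manifolds of infinite $(n-2)$-width. The cubical width inequality of Bi-Zhu \cite[Theorem B]{BZ} allows every $c>c_*$ without a spin assumption, and so implies \eqref{cheng} for enlargeable manifolds. Corollary \ref{C:aspherical} has the sharp constant and requires no enlargeability. Neither of these two results has a local hypothesis like the one in Theorem \ref{T:cheng}. We also note that Davaux's theorem \cite{Davaux} rests on the $L^2$-index theorem, and is not contained in Theorem \ref{T:rigidity}.

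The construction closest to ours is the `quadratic reserve' of \cite{OAI2}. There too a weighted graph equation is solved, with right-hand side depending on the difference between the height and the weight, and the weight is updated by $\log W$. Its purpose is different, and it remains within the case $c=\frac14$. Simultaneous conformal changes of metric and weight appear in \cite{BZ}, and the first variation argument for rigidity follows the classical pattern of Bourguignon and Kazdan-Warner \cite{KW}. The new ingredients here are Lemma \ref{L:kato} and the use of $u-\varphi$ as a bounded conformal exponent.

\subsection{Examples}
On hyperbolic space we have $\Lambda_c=\frac{(n-1)^2}{4}-c\,n(n-1)$, which is positive for every $c<c_*$. Since no metric bi-Lipschitz to the hyperbolic one has uniformly positive scalar curvature \cite{GL}, the range of $c$ in Theorem \ref{T:pointwise} cannot be enlarged.

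For $n\geq4$, the product $\mathbb{H}^{n-2}\times S^2$ with a sufficiently small sphere has $R>0$ and $\Lambda_0>0$. After rescaling it violates \eqref{cheng}, although its $(n-3)$-width is infinite. Thus the dimension $n-2$ in Theorem \ref{T:cheng} cannot be lowered.

Finally, Cheng's estimate is usually derived from volume comparison through the inequality $2\sqrt{\Lambda_0}\leq\mathrm{ent}$, where $\mathrm{ent}$ denotes volume entropy. Kazaras-Song-Xu \cite{KSX} have constructed metrics with $R\geq-6$ and $\mathrm{ent}>2$ on closed hyperbolic 3-manifolds. Corollary \ref{C:aspherical} therefore has no counterpart for the volume entropy.

\appendix

\section{Existence and Regularity for the Weighted Jang Equation}\label{appA}

Here we solve equation \eqref{jang}. The argument is standard. The gradient estimate is of the type introduced by Korevaar \cite{Korevaar}, and together with the exhaustion by closed manifolds it follows the treatment of a linear right-hand side in \cite{OAI2}. The notation is that of Section \ref{sec2}, and we write $H[u]$ for the weighted mean curvature of the graph of $Tu$.

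\begin{proposition}\label{P:existence}
Let $\varphi$ and $\varphi_0$ be smooth functions on a Riemannian manifold $(M^n,g)$, and let $T,\mu,\beta>0$. Set $\Phi(s)=\mu\tan(\beta s)$ and $s_0=\frac{\pi}{2\beta}$. Then there is a smooth function $u$ with $|u-\varphi_0|<s_0$ such that
\begin{equation}\label{jang2}
H[u]=\Phi(u-\varphi_0).
\end{equation}
If in addition $(M^n,g)$ has bounded geometry, and $\nabla\varphi$, $\nabla\varphi_0$ and each of their covariant derivatives are bounded, then each covariant derivative of $u-\varphi_0$ is bounded.
\end{proposition}

\begin{proof}
We begin with interior estimates for a smooth solution. Let $\chi$ and $\zeta$ be compactly supported smooth functions with values in $[0,1]$, such that $\chi=1$ on the support of $\zeta$. Constants $C$ will depend only on $T$, $\mu$, $\beta$, and on bounds over the support of $\chi$ for the Ricci curvature and for the first two derivatives of $\varphi$, $\varphi_0$, $\chi$, and $\zeta$.

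For small $\epsilon>0$ let $u_+=\varphi_0+s_0-\epsilon\chi$. On the support of $\chi$ we have $H[u_+]\leq C$, independently of $\epsilon$. Fix $\epsilon$ so that $\Phi(s_0-\epsilon)>C$. Since $u<u_+$ wherever $\chi=0$, if $u-u_+$ were positive somewhere then it would attain a positive maximum at a point with $\chi>0$. At this point
\begin{equation}
\Phi(s_0-\epsilon)\leq\Phi(u-\varphi_0)=H[u]\leq H[u_+]\leq C,
\end{equation}
which is impossible. The same reasoning applies from below, and hence $|u-\varphi_0|\leq s_0-\epsilon\chi$. In particular $H$, $\Tr A$, and $\Phi'(u-\varphi_0)$ are bounded on the support of $\zeta$.

Next, since $\Phi'\geq\mu\beta$, on this support
\begin{equation}
J(H)=\Phi'\cdot\left(\frac{W^2-1}{TW}-J(\varphi_0)\right)\geq\frac{\mu\beta}{T}W-C,
\end{equation}
and so \eqref{jacobi} gives $\mathcal{L}W^{-1}\leq CW^{-1}-\mu\beta/T$. Moreover $|\mathcal{L}\zeta|\leq C$, because $\hat\Delta\zeta=\Delta\zeta-\nabla^2\zeta(J,J)-J(\zeta)\Tr A$. Let $m=\max\zeta W$. The nonnegative function $W^{-1}-\zeta/m$ vanishes at some point, and there we have $W^{-1}\leq1/m$ and
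\begin{equation}
-\frac Cm\leq\frac{\mathcal{L}\zeta}{m}\leq\mathcal{L}W^{-1}\leq\frac Cm-\frac{\mu\beta}{T}.
\end{equation}
Therefore $\zeta W\leq C$. With this gradient bound, \eqref{jang2} is a uniformly elliptic equation in divergence form. The H\"older estimate for the gradient and Schauder theory \cite[Theorem 13.1 and Chapter 6]{GT} then provide interior bounds for all higher derivatives.

Suppose now that $M^n$ is closed, and replace $\varphi_0$ by $\tau\varphi_0$ with $\tau\in[0,1]$. For $\tau=0$ a solution is $u=0$. The linearized operator has zeroth order coefficient $-\Phi'<0$ and is therefore invertible, so the set of $\tau$ for which a solution exists is open. It is closed by the estimates above with $\chi=\zeta=1$. Thus there is a solution for $\tau=1$.

In general, exhaust $M^n$ by compact smooth domains. Embed each of them in a closed manifold, by doubling a slightly larger domain, and extend $g$, $\varphi$, and $\varphi_0$ smoothly. The solutions on these closed manifolds obey the interior estimates on any fixed compact subset of $M^n$, uniformly along the sequence. A subsequence therefore converges locally smoothly to a solution on $M^n$ with $|u-\varphi_0|<s_0$. Under the additional hypotheses, the cut-off functions and all constants may be chosen uniformly on balls of a fixed radius, and the last assertion follows.
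\end{proof}

\end{document}
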